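\documentclass[aps,pre,twocolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\Pb}{\mathsf{P}}
\newcommand{\Eb}{\mathsf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{How an ideal gas can give a Brownian particle a definite diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been argued that mechanics forbids any medium to give a wandering particle a definite diffusivity, so that 1/f-noise is unavoidable. We decide this question for a deterministic, reversible, Galilean-invariant system: a spherical shell of any fixed mass in a three-dimensional Maxwellian ideal gas of any fixed density. The shell reflects atoms elastically at all relative speeds below an arbitrarily high threshold, and above it only within narrow windows of speed. No kinetic limit is taken, and all recollisions are kept. We prove that the path converges to Brownian motion with a nonrandom positive diffusivity, that the displacement density becomes uniformly Gaussian, and that diffusivity fluctuations have a bounded spectrum. For the ordinary hard sphere we prove a diffusive lower bound on the displacement and a $t^{-3/2}$ upper bound on its density.
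\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The question and its present state}

Noise with a 1/f spectrum is usually attributed to slow processes hidden in a sample. Kuzovlev \cite{K} proposed that no such processes are needed, because mechanics itself leaves the rate of any transport undetermined. His test case is a Brownian particle (BP) in an equilibrium medium. He combines the Liouville equation with a physically motivated bound on the conditional friction force. He concludes that the displacement cannot become Gaussian in any medium, even an ideal gas \cite{K2}, and that the diffusivity has flicker fluctuations. The argument is semi-heuristic.

Rigorous work has left the matter undecided for a gas. Brownian behavior is known for linear oscillator baths \cite{FKM}, for periodic fixed scatterers \cite{BS}, and for a quantum particle weakly coupled to phonons \cite{DK}. In gases it has been derived mainly in limits that suppress recollisions: large mass \cite{DGL} or vanishing density \cite{BGS,LT,MS}. The recent result of Bodineau and Le Bris \cite{BL} concerns a mean-field limit in dimension at least four.

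At fixed parameters less is known. In one dimension there is a limit theorem for equal masses \cite{H}, and there are variance bounds for unequal ones \cite{ST}. Erd\H{o}s and Tuyen \cite{ET} proved ergodicity in higher dimensions for a BP confined by a barrier. Closest to our result, Boldrighini and Soloveitchik \cite{BoS} proved diffusion for a rod that moves along one axis through a planar gas, which is in equilibrium along that axis. We know of no central limit theorem for a free particle of fixed mass in a three-dimensional Maxwellian gas of fixed density. Here we prove one, for a collision rule that is modified at high speeds.

\subsection{Idea of the answer and plan}

An ideal gas remembers the BP in two ways. A reflected atom may return, and a new atom cannot arrive along a line that would have caused an earlier reflection. Our estimate for the probability of such a link across a time gap $t$ is of order $1/t$, which just fails to be integrable.

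Three observations overcome this. First, Galilean invariance forces the position of the BP to spread, so any given atom is hard to meet again. Second, a rare strong collision carries the BP out of whatever cloud of atoms it has gathered, and this happens often enough to erase the past. Third, a long link disturbs the BP only briefly, unless a second long link follows it. This last fact improves $1/t$ to $t^{-4/3+o(1)}$.

Section II states the results. Section III derives estimates from the equilibrium measure, and Section IV proves the loss of memory.

\section{Phenomenology of the wandering particle}

\subsection{Formulation of the problem}

We set the atomic mass, the temperature and the radius of the BP equal to one. The BP is a thin spherical shell of mass $M$, with center $R(t)$ and velocity $V(t)$. Initially $R=0$, the velocity is Maxwellian, and the atoms form an independent Poisson process in $\mathbb R^3\times\mathbb R^3$ with intensity
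\[
\mu(dx\,dv)=\rho f(v)\,dx\,dv,\qquad f(v)=\frac{e^{-v^2/2}}{(2\pi)^{3/2}} .
\]
Angle brackets denote the average over this ensemble.

Atoms move freely and do not interact with each other. Fix a set $G\subset[0,\infty)$ that is a locally finite union of closed intervals. Suppose an atom reaches the shell, from either side, at the point $R+\omega$ with relative velocity $g=v-V$. If $|g|\notin G$, it passes through. If $|g|\in G$, it is reflected elastically:
\begin{equation}
V'=V+\gamma(g\cdot\omega)\omega,\quad v'=v-M\gamma(g\cdot\omega)\omega, \label{coll}
\end{equation}
where $\gamma=2/(M+1)$. This rule preserves $|g|$, energy, momentum, angular momentum and phase volume. It is reversible, isotropic and Galilean invariant. The ordinary hard sphere is the case $G=[0,\infty)$ with no atoms inside.

Let $\varepsilon_k$ be the length of $G\cap[k,k+1]$. The main result assumes that, for some $c_0$ and all large integers $k$,
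\begin{equation}
\varepsilon_k\ge e^{-c_0k},\qquad k^\alpha\varepsilon_k\to0\ \text{ for every }\alpha. \label{win}
\end{equation}
An example, with $g_*$ as large as one likes, is
\[
G=[0,g_*]\cup\bigcup_{k\ge1}[k,k+e^{-k}].
\]

\subsection{The diffusion law and its coefficient}

Let $W(t,R)$ be the density of the displacement. The diffusivity measured over a time $\tau$ is
\[
\Delta_\tau(t)=|R(t+\tau)-R(t)|^2/6\tau .
\]

\textbf{Result I.} \emph{Assume (\ref{win}), and let $M>0$ and $\rho>0$ be arbitrary.}

\emph{(a) As $t\to\infty$, $|\langle V(0)\cdot V(t)\rangle|\le t^{-4/3+o(1)}$, and}
\[
D=\frac13\int_0^\infty\langle V(0)\cdot V(t)\rangle\,dt>0 .
\]
\emph{As $\lambda\to\infty$, the process $R(\lambda t)/\sqrt\lambda$ converges in law to Brownian motion with variance $2Dt$ per coordinate.}

\emph{(b) As $t\to\infty$,}
\[
t^{3/2}\sup_R\Big|W(t,R)-\frac{e^{-R^2/4Dt}}{(4\pi Dt)^{3/2}}\Big|\to0 .
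\]

\emph{(c) For each $\tau>0$, the autocovariance of $\Delta_\tau$ at lag $t$ is at most $t^{-4/3+o(1)}$ in absolute value. Its spectral density is therefore bounded and continuous, including at zero frequency. The time average of $\Delta_\tau$ converges almost surely to $\langle R^2(\tau)\rangle/6\tau$, which tends to $D$ as $\tau\to\infty$.}

The second result does not need (\ref{win}). Put
\[
\kappa_2=2\pi\rho\,\big\langle v^2\,|v-V|\,1_G(|v-V|)\big\rangle ,
\]
with $v$ and $V$ independent and Maxwellian.

\textbf{Result II.} \emph{For every $G$, including the ordinary hard sphere, and for all $t\ge1$ and $\alpha\ge2$,}
\begin{gather}
\langle R^2(t)\rangle\ge\frac{9t^2}{3M+\kappa_2t},\qquad W(t,R)\le Ct^{-3/2}, \label{II1}\\
\int|\nabla\ln W|^\alpha\,W\,dR\le C_\alpha t^{-\alpha/2}. \label{II2}
\end{gather}

Throughout, $C$ and $c$ denote positive constants that may depend on $M$, $\rho$ and $G$.

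\section{Microscopic approach}

\subsection{Liouville measure, old atoms and fresh atoms}

On a torus with finitely many atoms, our rule is a bijection from incoming to outgoing boundary states that preserves the flux measure. The standard construction of billiard flows \cite{CFS} then gives an almost everywhere defined reversible flow preserving the Gibbs measure. In equilibrium, reflections occur at the mean rate
\begin{equation}
\rho f(v)\,|g\cdot\omega|\,1_G(|g|)\,dv\,d\omega, \label{flux}
\end{equation}
averaged over the Maxwellian $V$.

By (\ref{flux}), during a fixed time the speeds of the BP and of all reflected atoms are bounded in probability, uniformly in the size of the torus. Only finitely many atoms can reach a bounded region in that time. Hence the motion stabilizes as the torus grows. This defines the infinite system for all times. Seen from the BP, it is stationary and reversible.

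We identify $(x,v)$ with the \emph{line} $u\mapsto x+uv$. For a time interval $I$, let $\cT(I)$ be the set of lines that come within distance $1$ of $R(u)$ at some $u\in I$. Let $\cH(I)\subset\cT(I)$ be the set of lines that satisfy the reflection condition at some $u\in I$.

Start observing at a time $t_0\le0$. At time $s$, an atom is \emph{old} if it has been reflected in $(t_0,s]$, and \emph{fresh} otherwise. The \emph{history} consists of $V(t_0)$ and the data of all first reflections so far. It determines the path of the BP and the motion of the old atoms. We call $\cH(t_0,s]$ the \emph{shadow}.

The history reveals exactly the atoms whose initial lines lie in the shadow. By the strong Markov property of Poisson processes \cite{Z}, the fresh atoms are conditionally Poisson with intensity $\mu$ outside the shadow. This also holds at stopping times. Thus first reflections have the conditional intensity (\ref{flux}), restricted to lines outside the shadow.

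Their total intensity, and the growth rate of $\mu(\cH)$, are at most
\[
\kappa(V)=2\pi\rho\int|g|\,1_G(|g|)\,f(V+g)\,dg .
\]
Under (\ref{win}), splitting this integral at $|g|=|V|/2$ gives
\begin{equation}
\kappa(V)\le C_\alpha(1+|V|)^{-\alpha}\quad\text{for every }\alpha. \label{kap}
\end{equation}

We use two standard facts about marked point processes \cite{J}. The density of a given sequence of first reflections is the product of their intensities, times the exponential of minus the integrated total intensity. Also, for a nonrandom function $h\ge0$ of the initial line,
\begin{equation}
\Big\langle\exp\Big[\sum_{\rm old}h-\int_{\cH(t_0,s]}(e^h-1)\,d\mu\Big]\Big\rangle\le1. \label{exp}
\end{equation}

\subsection{Galilean invariance and the friction force}

We now prove Result II. The method is a Cram\'er--Rao argument, of the kind used for thermodynamic uncertainty relations \cite{De}.

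Take $t_0=0$ and add a vector $b$ to all initial velocities. By Galilean invariance, $R(t)$ becomes $R(t)+bt$. On the other hand, the law of the history is multiplied by $Z_b$, where
\begin{align*}
\ln Z_b={}&M\big(b\cdot V(0)-\tfrac12b^2\big)+\sum_{\rm old}\big(b\cdot v_i-\tfrac12b^2\big)\\
&-\int_{\cH(0,t]}\big(e^{b\cdot v-b^2/2}-1\big)\,d\mu
\end{align*}
and the $v_i$ are initial velocities. Hence $\langle\phi(R(t)+bt)\rangle=\langle Z_b\,\phi(R(t))\rangle$.

We may differentiate at $b=0$ by dominated convergence. Indeed, $\int_0^t|V|\,du$ has all exponential moments, by stationarity and Jensen's inequality. So does $\sum_{\rm old}(1+|v_i|)$, by (\ref{exp}), the Cauchy--Schwarz inequality and the bound
\[
\int_{\cH(0,t]} e^{\theta|v|}\,d\mu\le C_\theta\int_0^t(1+|V|)\,du .
\]
For smooth $\phi$ with bounded gradient we obtain
\begin{gather}
t\,\langle\nabla\phi(R(t))\rangle=\langle\Pi_t\,\phi(R(t))\rangle, \label{ibp}\\
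\Pi_t=MV(0)+\sum_{\rm old}v_i-\int_{\cH(0,t]}v\,d\mu . \nonumber
\end{gather}

The process $\Pi_t$ is a martingale with $\langle\Pi_t^2\rangle\le3M+\kappa_2t$. Taking for $\phi$ the three coordinates gives $\langle\Pi_t\cdot R(t)\rangle=3t$. The Cauchy--Schwarz inequality then yields the first bound in (\ref{II1}).

By (\ref{ibp}), the gradient of the law of $R(t)$ is a finite measure. The law therefore has a density, and
\begin{equation}
\nabla\ln W(t,R)=-t^{-1}\,\Eb[\,\Pi_t\mid R(t)=R\,]. \label{score}
\end{equation}
The Burkholder--Rosenthal inequality gives $\langle|\Pi_t|^\alpha\rangle\le C_\alpha t^{\alpha/2}$, which proves (\ref{II2}).

Finally, put $\psi_t(y)=t^{3/2}W(t,\sqrt t\,y)$. By (\ref{II2}) with $\alpha=4$, the functions $\psi_t^{1/4}$ and their gradients are bounded in $L^4(\mathbb R^3)$. By Morrey's inequality, the $\psi_t$ with $t\ge1$ are uniformly bounded and uniformly equicontinuous. This completes the proof of Result II.

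\subsection{Atoms that meet the particle twice}

Put $d\tilde\mu=e^{|v|}d\mu$. For $r\ge1$ define the set of lines
\[
B(s,y,r)=\{(x,v):|x+sv-y|\le r(1+|v|)\}.
\]
Then $\tilde\mu(B(s,y,r))\le Cr^3$, and
\begin{equation}
\tilde\mu\big(B(s,y,r)\cap B(s',y',r')\big)\le C\Big(\frac{rr'}{|s-s'|}\Big)^3. \label{two}
\end{equation}
To see this, note that the map $(x,v)\mapsto(x+sv,x+s'v)$ has Jacobian $|s-s'|^3$. Apply this on each shell $j\le|v|<j+1$ and sum with the Gaussian weight.

We have $\cT[s,s+1]\subset B(s,R(s),r_s)$, where $r_s=1+\int_s^{s+1}|V|\,du$ has all moments. Summing (\ref{two}) over unit intervals gives, for $L\ge1$,
\begin{equation}
\big\langle\mu\big(\cT(-\infty,s-L]\cap\cT[s,s+1]\big)\big\rangle\le CL^{-2}. \label{ghost}
\end{equation}

A \emph{return} of an atom is a reflection that follows an earlier reflection of the same atom. Its \emph{delay} is the time since the previous one. Let $\lambda_L$ be the mean number, per unit time, of returns with delay at least $L\ge2$. We claim that
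\begin{equation}
\lambda_L\le CL^{-2}. \label{ret}
\end{equation}

If such a return occurs in $(0,L/2]$, the atom flies freely from time $-L/2$ or earlier until that return. Delete this atom from the configuration at time $0$. The path of the BP between the two reflections does not change. (A similar deletion is used in \cite{BL}.) Mecke's formula, $\langle\sum_{z\in\Gamma}F(z,\Gamma\setminus z)\rangle=\int\langle F(z,\Gamma)\rangle\,\mu(dz)$ for the Poisson configuration $\Gamma$, therefore gives
\[
\tfrac12L\lambda_L\le\big\langle\mu\big(\cT(-\infty,-L/2]\cap\cT[0,L/2]\big)\big\rangle .
\]
By (\ref{ghost}) the right side is at most $C/L$, which proves (\ref{ret}).

\subsection{Good histories}

From now on we assume (\ref{win}). Fix a large time $T$ and put
\begin{gather*}
\Lambda=\ln T,\quad q=\Lambda^{1/5},\quad K=\Lambda^{9/20},\quad \ell=\lceil\Lambda^a\rceil,\\
m_u=C_0\sqrt{\ln(T+u)},\qquad m=m_T .
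\end{gather*}
Thus $q\ll K\ll m$, and $m$ is of order $\Lambda^{1/2}$. The constants $C_0$ and $a$ are large. The exponents in all bounds written $\Lambda^C$ are independent of $a$, and we choose $a$ so that $\Lambda^C\ell^{-1/4}\to0$ for each of them. All estimates are uniform in $t_0$.

Let $R^*$ be an independent equilibrium path starting at the origin. For $2\le L\le T$ define
\[
h_L(x,v)=\!\sum_{j\ge L-1}\!\Pb\Big(\min_{|u-j|\le2}|x+uv-R^*(j)|\le\ln(T+j)\Big),
\]
where $j$ runs over integers. The $j$th event confines $R^*(j)$ to a volume at most $C(1+|v|)\ln^3(T+j)$. Hence (\ref{II1}) gives
\begin{equation}
h_L\le C\Lambda^3L^{-1/2}(1+|v|). \label{hL}
\end{equation}

Place the origin of space and time at $(R(s),s)$. An atom is \emph{within reach} if $|x|\le\ell\Lambda(1+|v|)$. Other atoms cannot touch the shell for a time $3\ell$, provided the speed of the BP stays below $2m$. We call the time $s$ \emph{good} if the history just before $s$ has three properties.

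(i) $|V(s-u)|\le m_u$ for all $0<u\le s-t_0$.

(ii) At most $\ell\Lambda^C$ old atoms are within reach. At most $C\Lambda$ of them have speed at least $q$, and none has speed above $\Lambda$.

(iii) For $L=\ell^{1/2}$ and for $L=T^{2/3}$, the current lines of the old atoms satisfy $\sum_{\rm old}h_L\le\Lambda^CL^{-1/2}$.

Each fixed time is good with probability at least $1-CT^{-10}$, as we now check. For (i), formula (\ref{flux}) shows that the speed exceeds $m_j$ during a given unit interval with probability at most $C(T+j)^{-cC_0^2}$. Sum this over $j$.

For the other properties, run the dynamics backward from the equilibrium state at time $s$. The current lines of the old atoms are exactly the lines of the first reflections in this reversed motion. Suppose $0\le h\le\eta(1+|v|)$, and apply (\ref{exp}) to $h/\eta$. With probability at least $1-T^{-10}$,
\begin{equation}
\sum_{\rm old}h\le e\int_{\cT(t_0,s]}h\,d\tilde\mu+10\eta\Lambda. \label{back}
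\end{equation}

Assume (i), and let $h$ be the indicator of being within reach. By (\ref{two}), the integral in (\ref{back}) is at most
\[
C\sum_{u\ge1}m_u^3\min\{1,(\ell\Lambda/u)^3\}\le\ell\Lambda^C .
\]
If we also require $|v|\ge q$, it is at most $C(\ell\Lambda)^3e^{-q^2/4}\le1$. The expected number of all atoms within reach with $|v|>\Lambda$ is at most $C(\ell\Lambda)^3e^{-\Lambda^2/4}$. This proves (ii).

For $h=h_L$, the integral in (\ref{back}) is at most
\[
C\sum_{u\ge1}\sum_{j\ge L-1}\frac{m_u^3\ln^3(T+j)}{(u+j)^3}\le\frac{\Lambda^C}{L}.
\]
Together with (\ref{hL}), this proves (iii).

Put $J=\lceil C_1\ln\Lambda\rceil$, with $C_1$ large, and $\ell'=(J+1)\ell$. We call the history at an integer time $n$ \emph{ready} if, conditionally on it, the expected length of the set of times in $[n,n+\ell']$ that are not good is at most $1/T$. By Markov's inequality,
\begin{equation}
\Pb(\text{not ready at }n)\le T^{-8}. \label{ready}
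\end{equation}

\section{How the particle forgets its past}

\subsection{A fresh start}

Fix a ready history at time $n$, and put $\sigma=n+\ell'$. Let $\nu$ be the Maxwellian law of $V$ conditioned on $|V|\le1$. Draw $V^*$ from $\nu$, independently of everything else.

We shall construct a random continuation of the history up to time $\sigma$, called a \emph{guided run}. It may be rejected along the way. It only serves to select a set of true trajectories and does not alter the dynamics.

After an accepted run, start a \emph{reference system} at $(R(\sigma),\sigma)$, with velocity $V^*$ and a new, complete Poisson gas. A \emph{clash} is either of two events:
\begin{itemize}
\item the line of an old atom satisfies the reflection condition along the reference path;
\item the reference BP reflects, for the first time, an atom whose line lies in the shadow $\cH(t_0,\sigma]$.
\end{itemize}

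The run will have the following properties, uniformly over ready histories.

(A) \emph{For some $p=T^{-o(1)}$, the true conditional law of the continuation dominates $p$ times the sub-probability law of accepted runs.}

(B) \emph{The run is accepted with probability $1-o(1)$, and then $V(\sigma)=V^*$.}

(C) \emph{The probability of acceptance followed by a clash is $o(1)$. The probability of acceptance followed by a clash at or after time $\sigma+T^{2/3}$ is at most $T^{-1/3+o(1)}$.}

A guided run contains exactly $J+2$ first reflections, which we call \emph{kicks}. We reject the run if a kick time is not good, or if the line chosen for a kicking atom lies in the shadow. Further grounds for rejection appear below.

\subsection{Strong kicks and transparent flights}

Put $\tau_0=\Lambda^{1/2}$ and $\tau_1=\Lambda^{3/5}$. Each of the kicks $0,\dots,J$ is made at a time $s$ for which some unit vector $e$ satisfies
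\begin{equation}
(R(s)-R(u))\cdot e\ge-\tfrac12K(s-u),\quad s-\tau_0\le u\le s. \label{rec}
\end{equation}

To find such a time for kick $0$, continue the history with no fresh reflections until $n+\tau_1+1$. By (\ref{kap}), this continuation has conditional probability at least $e^{-C\tau_1}\gg1/T$. By readiness, it contains a good time after $n+\tau_1$. Hence $|V|\le m$ on $[n,n+\tau_1]$.

Consider the running maxima, from time $n$, of the two functions $\pm R_1(s)+Ks/2$, where $R_1$ is the first coordinate. Between $n+\tau_0$ and $n+\tau_1$ their sum increases by at least $K\tau_1-4m\tau_0\ge K\tau_1/2$. Each is $2m$-Lipschitz and increases only when its function is at a record value. So, for one choice of sign, the record times in this interval have total length at least $K\tau_1/8m\ge1$. They satisfy (\ref{rec}) with $e=\pm e_1$. We choose the time of kick $0$ uniformly among them.

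For $1\le j\le J$, the time of kick $j$ is uniform in $[n+j\ell-1,n+j\ell]$. It will follow a straight flight of duration at least $\ell/2$, so (\ref{rec}) holds with $e=V/|V|$.

We now describe one kick. Let $V$ be the velocity just before it. By (\ref{rec}), $V\cdot e\ge-K/2$. Hence $k=\lfloor|V+2Ke|\rfloor$ satisfies $K\le k\le2m$. Choose the incoming velocity $w$ uniformly from the set
\[
|w+2Ke|\le K,\qquad|w-V|\in G\cap[k,k+1].
\]
Each sphere about $V$ with radius in $[k,k+1]$ meets the first ball in an area at least $\pi(K-1)^2$. The set therefore has volume at least $K^2\varepsilon_k$, and $w$ falls in any ball of radius $r$ with probability at most $Cr^2/K^2$.

Choose $\omega$ independently and uniformly from the cap $|\omega-e|\le K/10m$. Then $w\cdot\omega\le-0.99K$ and $(w-V)\cdot\omega\le-K/3$.

\emph{The kicking atom is almost always available.} Its line is $x(u)=R(s)+\omega-w(s-u)$. For $s-\tau_0\le u<s$, inequality (\ref{rec}) and property (i) give
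\[
(x(u)-R(u))\cdot\omega\ge1+0.3K(s-u)>1 .
\]
So the line does not touch the shell during this period. If it touches the shell at a lag in $[j,j+1]$, then $w$ lies within $Cm_j/j$ of $(R(s)-R(s-j))/j$. The line is thus in the shadow with probability at most
\begin{equation}
C\sum_{j\ge\tau_0-1}\frac{m_j^2}{j^2K^2}\le C\Lambda^{-2/5}. \label{shad}
\end{equation}

\emph{The outgoing velocity is spread out.} The part of a sphere of radius $r$ on which a fixed linear coordinate lies in an interval $dy$ has area at most $2\pi r\,dy$. Hence, given $\omega$, the variable $g\cdot\omega$ has density at most $Cm/K^2$. The density of $\omega$ is at most $Cm^2/K^2$. The map $(g\cdot\omega,\omega)\mapsto V'$ in (\ref{coll}) has Jacobian $\gamma^3(g\cdot\omega)^2\ge cK^2$. The density of $V'$ is therefore at most
\begin{equation}
Cm^3/K^6\le C\Lambda^{-6/5}. \label{dens}
\end{equation}

\emph{The following flight is undisturbed.} Let $\cG=\{g:|g|\in G\}$. By (\ref{win}), $\cG$ has finite volume, and its part with $|g|\ge q$ has volume smaller than every negative power of $\Lambda$. We reject the run if $|V'|<2q$, or if $v-V'\in\cG$ for an old atom within reach.

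By (\ref{dens}), the first event has probability $O(\Lambda^{-3/5})$. For the second, use (ii). The atoms with $|v|\ge q$ contribute $O(\Lambda\cdot\Lambda^{-6/5})$. The others satisfy $|v-V'|\ge q$ when $|V'|\ge2q$, and contribute less than any negative power of $\Lambda$.

In an accepted run the BP then flies straight until the next kick. Old atoms within reach pass through the shell, the other old atoms cannot arrive, and the kicking atom recedes. Including (\ref{shad}), these rejections have total probability $O(J\Lambda^{-1/5})=o(1)$.

\emph{The BP slows down.} In all cases $|V'|\le|V|+6K\le2m$. When $e=V/|V|$, the component of $V$ perpendicular to $\omega$ is at most $K/10$, so
\[
|V'|\le|1-\gamma|\,|V|+7K .
\]
Since $|1-\gamma|<1$, for large $C_1$ the velocity $V_J$ after kick $J$ satisfies $2q\le|V_J|\le CK$.

\subsection{The last kick and the probability of the run}

The time $s_*$ of the last kick is uniform in $[\sigma-1/\Lambda,\sigma]$. Put $k=\lceil(|V_J|+1)/\gamma\rceil$, so that $q\le k\le CK$.

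Consider an auxiliary law $\pi_0$ under which $g$ is uniform on $\{|g|\in G\cap[k,k+1]\}$ and $\omega$ is uniform on the hemisphere $g\cdot\omega<0$. The increment $\xi=\gamma(g\cdot\omega)\omega$ has a uniform direction. Given $|g|$, its length is uniform on $[0,\gamma|g|]$. Its density is thus at least $cK^{-3}$ on the ball $|\xi|\le\gamma k$, which contains every possible value of $V^*-V_J$.

Draw $(g,\omega)$ from $\pi_0$ conditioned on $V_J+\xi=V^*$, and use the incoming velocity $w=V_J+g$. Averaged over $V^*$, the law of $(g,\omega)$ is at most $CK^3\pi_0$.

This atom approaches from outside, so it does not touch the shell during the preceding straight flight. Under $\pi_0$, a ball of radius $r$ contains $w$ with probability at most $r^2$. As in (\ref{shad}), the line lies in the shadow with probability at most
\[
CK^3\sum_{j\ge\ell/2-1}(m_j/j)^2\le\Lambda^C/\ell .
\]

We also reject the run if an old atom that was within reach at kick $J$ lies within distance $5\Lambda\ell^{1/2}$ of $R(s_*)$ at time $s_*$. Condition on the history before kick $J$ and on the two kick times. By (\ref{dens}), $R(s_*)$ has density at most $C\ell^{-3}$. By (ii), this rejection has probability at most
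\[
C\ell\Lambda^C(\Lambda\ell^{1/2})^3\ell^{-3}=o(1).
\]
The atom of kick $J$ has speed below $\Lambda$ and is at distance at least $K\ell/6$ at time $s_*$.

Consequently, \emph{apart from the last kicking atom, no old atom can touch the shell between $s_*$ and $\sigma+\ell^{1/2}$, as long as $|V|\le m$}. The last kicking atom recedes during $(s_*,\sigma]$. Hence $V(\sigma)=V^*$.

We now compare the guided law with the true one. At each kick, the guided density of $(s,w,\omega)$ is at most $\Lambda^C/\varepsilon_k\le e^{Cm}$. The true intensity (\ref{flux}) is at least $e^{-CK^2}$, because $|w|\le CK$ and $|g\cdot\omega|\ge1$. By (\ref{kap}), the integrated total intensity is at most $C\tau_1$, since the flights at speeds above $2q$ contribute $o(1)$.

Up to any time before rejection, the ratio of the two densities is therefore at most
\[
1/p:=\exp\big(C\Lambda^{9/10}\ln\Lambda\big)=T^{o(1)} .
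\]
This proves (A).

It remains to bound the chance that a kick time is not good. The density of each kick time is at most $\Lambda$. By the comparison just made and by readiness, this chance is at most $(J+2)\Lambda/(pT)=o(1)$. This proves (B).

\subsection{Clashes are unlikely}

Write $R^*(u)$ for the reference displacement at time $\sigma+u$. Its law is at most $C$ times the equilibrium law. It is independent of $s_*$ and of the history before the last kick. Except with probability $CT^{-10}$, its speed is at most $m_u$ for all $u$. We count only clashes that occur while this bound holds.

\emph{Old atoms other than the last one.} Use coordinates centered at $(R(s_*),s_*)$. If such an atom touches the reference shell at a time $u\in[j,j+1]$, then the $j$th event in the definition of $h_L$ occurs. By (iii), the probability of a touch at some $u\ge L$ is at most $\Lambda^CL^{-1/2}$, for both values of $L$. No touch is possible for $u<\ell^{1/2}$. This gives both bounds in (C) for these atoms.

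\emph{The last kicking atom.} Its outgoing velocity $v'$ satisfies
\[
v'\cdot\omega=V^*\cdot\omega+|g\cdot\omega|\ge q-2 .
\]
It can be caught only if $|R^*(u)|\ge(q-2)u$ for some $u>0$. By the maximal ergodic inequality, this has probability at most $C/q$.

For a late encounter we need more. On accepted runs, $(V_J,w,\omega)$ has density at most $e^{CK}$, by (\ref{dens}) and (\ref{win}). At fixed $\omega$, the map (\ref{coll}) preserves volume. So $(V^*,v')$ also has density at most $e^{CK}$.

Given $V^*$, the reference path is independent of $v'$. A touch during $[j,j+1]$ puts $v'$ within $C\ln(T+j)/j$ of $R^*(j)/j$. Summing the volumes of these balls bounds the probability of a touch after time $L=T^{2/3}$ by $e^{CK}\Lambda^CL^{-2}=T^{-4/3+o(1)}$.

\emph{Atoms in the shadow.} The probability of such a clash in a given period is at most the expected $\mu$-measure of the shadow lines that the reference shell meets in that period. By (\ref{kap}), the part of the shadow created after kick $J$ has total measure $o(1)$.

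The earlier part was created before time $\sigma-\ell$. By (\ref{two}) and (i), it contributes at most
\[
C\sum_{u\ge\ell}\sum_{j\ge0}\frac{m_u^3m_j^3}{(u+j)^3}\le\frac{\Lambda^C}{\ell}.
\]
For clashes after $\sigma+L$, the whole shadow contributes the same sum taken over $u\ge1$ and $j\ge L-1$. That sum is at most $\Lambda^C/L$. This completes the proof of (C).

\subsection{Two copies of the system}

Take two equilibrium copies, observed from $t_0$ and independent up to time $0$. We shall couple their futures so that their velocities $V^{(1)}$ and $V^{(2)}$ satisfy
\begin{equation}
\Pb\big(V^{(1)}\not\equiv V^{(2)}\text{ on }[T,T+T^{2/3}]\big)\le T^{-4/3+o(1)}. \label{main}
\end{equation}
The construction uses the splitting device of Markov chain theory \cite{N}. Coupling a mechanical path to a simpler one until a recollision or a shadowed collision occurs is also the strategy of \cite{LT}. Here the comparison system is the full equilibrium gas.

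We make successive \emph{attempts}, the first at time $0$. Suppose an attempt begins at the integer time $n$. If either history is not ready, we abandon the construction and continue the copies independently. Otherwise we toss a coin that shows heads with probability $p$. On heads, we make guided runs of both copies with the same $V^*$.

If the coin shows tails, or if the run of a copy is rejected, we instead continue that copy to time $\sigma$ by the normalized remainder in (A). Each copy then has its true conditional law.

If both runs are made and accepted, a \emph{common phase} begins at $\sigma$. We draw one reference gas. Each copy receives its own old atoms and those reference atoms that lie outside its own shadow, placed relative to its own BP. This is again the true conditional law. Both velocities equal the reference velocity until the first clash of either copy, which ends the phase.

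A clash is a stopping time, and the unexplored gas is still Poisson at that time. We continue each copy by its true law to the next integer time and begin a new attempt. If there was no common phase, the new attempt begins at $\sigma$.

By (B) and (C), each attempt from ready histories produces an endless common phase with probability at least $p/2$. Put $N=\lceil\Lambda^2/p\rceil=T^{o(1)}$. More than $N$ attempts occur with probability at most $e^{-\Lambda^2/2}$. By (\ref{ready}), the construction is abandoned before $2T$ with probability at most $CT^{-7}$. We discard these two events.

Put $L=T^{2/3}$ and $L_1=T/2N$. For every unit interval $I=[s,s+1]$,
\begin{equation}
\Pb(\text{a phase of length}\ge L_1\text{ ends in }I)\le CL_1^{-2}. \label{end}
\end{equation}
Indeed, if an old atom ends the phase, one copy has a return in $I$ with delay at least $L_1$, and (\ref{ret}) applies. If a shadowed atom ends it, the line of that atom lies in $\cT(t_0,s+1-L_1]\cap\cT(I)$ for one copy. The intensity of first reflections bounds the probability by the expected measure of this set, and (\ref{ghost}) applies. Both estimates are available because each copy is in equilibrium.

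Now suppose the velocities differ at some time in $[T,T+L]$. All common phases begun before that time have ended. The time spent outside them is at most $N(\ell'+1)=T^{o(1)}$. Hence one of them has length at least $L_1$. Consider the first such phase.

If it ends in $[T-2NL,T+L]$, then (\ref{end}) bounds the probability by
\[
CNL\,L_1^{-2}=T^{-4/3+o(1)} .
\]

If it ends earlier, some later attempt must have a finite common phase of length at least $L$. Otherwise the remaining attempts would cover a time of at most $N(L+\ell'+1)<2NL$. Condition at the end of the first long phase, and use (\ref{end}) and then (C). The probability is at most
\[
CT\,L_1^{-2}\cdot N\,T^{-1/3+o(1)}=T^{-4/3+o(1)} .
\]
This proves (\ref{main}).

\subsection{The Gaussian law and the spectrum}

Let $X$ be a functional of the velocity on a fixed bounded interval, with all moments finite. Let $X_T$ be its translate by $T$. Let $\mathcal F$ be generated by the velocities at negative times.

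The two copies are independent at time $0$. Hence, given the history of the first copy, the conditional mean of $X_T^{(2)}$ is $\langle X\rangle$. Apply H\"older's inequality to $X_T^{(1)}-X_T^{(2)}$, use (\ref{main}), and let $t_0\to-\infty$. For each $r\ge1$ we obtain
\begin{equation}
\big\|\Eb[X_T\mid\mathcal F]-\langle X\rangle\big\|_r\le T^{-4/(3r)+o(1)} . \label{cond}
\end{equation}

Letting $r\downarrow1$ shows that any two such functionals have covariance at most $T^{-4/3+o(1)}$ in absolute value. In particular, the velocity process is mixing, and its autocorrelation is integrable. It follows that $\langle R^2(t)\rangle/6t\to D$. By (\ref{II1}), $D\ge3/(2\kappa_2)>0$. The covariance bound applied to $\Delta_\tau$, together with the ergodic theorem, proves part (c).

For the limit process we use two theorems. Let $S_n$ be the partial sums of a stationary, ergodic, centered, square-integrable adapted sequence, and suppose that
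\[
\sum_n n^{-3/2}\,\|\Eb[S_n\mid\mathcal F]\|_2<\infty .
\]
Then $S_n$ differs by $o(\sqrt n)$ in $L^2$ from a martingale with stationary ergodic square-integrable increments \cite{MW}. Moreover, the rescaled path of $S_n$ converges in law to a multiple of Brownian motion \cite{PU}.

Taking $r=2$ in (\ref{cond}) gives $\|\Eb[R(n)\mid\mathcal F]\|_2\le n^{1/3+o(1)}$. So the hypothesis holds for each coordinate of $R$. The second theorem gives tightness. The first, with the martingale central limit theorem, identifies the joint limit of the three coordinates. By isotropy its covariance is $2Dt$ times the identity. Noninteger times cause no change, because $\int_k^{k+1}|V|\,du$ has all moments. This proves part (a).

Finally, the rescaled densities $\psi_t$ of Section III\,B converge weakly to the Gaussian density. They are also tight and uniformly equicontinuous, so they converge uniformly. This proves part (b) and completes Result I.

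\subsection{What becomes of the flicker argument}

In our units, the friction equation of \cite{K} identifies the conditional mean force with $\nabla\ln W$. The argument there then assumes that this force is at most $Ct^{-1/2}$ for \emph{every} displacement. That would rule out Gaussian tails.

Our results show how much of this assumption is true. By (\ref{II2}), the bound holds in every mean of finite order, even for the ordinary hard sphere. Under (\ref{win}) it does not hold uniformly. If it did, the functions $\ln\psi_t$ would have a common Lipschitz constant, and so would their quadratic limit.

Formula (\ref{score}) gives the reason. The quantity $\nabla\ln W$ measures a conditional fluctuation of the momentum brought by incoming atoms. Conditioning on a large displacement selects a large fluctuation of this kind. No restoring potential is involved, so there is no conflict with translation invariance.

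\section{Conclusion}

An infinite ideal gas can give a particle of fixed mass a definite diffusivity and a Gaussian diffusion law, with no 1/f-noise in the diffusivity. We assumed no independence of successive collisions. The only randomness was that of the initial Gibbs state. Thus the Liouville equation, reversibility, the conservation laws and an infinite number of atoms do not by themselves force flicker noise.

Result I has two limits. Our collision rule depends on the relative speed and is not derived from a potential. We have also treated only equilibrium, and not the mobility under an applied force.

In particular, we have not proved the Gaussian law for the ordinary hard sphere, for which only Result II and the estimates (\ref{ghost}) and (\ref{ret}) are established here. The missing step is the fresh start of Section IV\,A, since a hard sphere must push its way out of a cloud of old atoms. If properties (A)--(C) can be proved for it, the coupling argument gives the same conclusions.

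\end{document}
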